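\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[top=2.25cm, bottom=2cm, left=2cm, right=2cm]{geometry}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\e}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Unitary representations of good parity and Arthur packets]
{Unitary representations of good parity and Arthur packets for real and p-adic $Sp(2n)$ and $SO(2n+1)$}
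\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{22E46 (primary); 22E50, 11F70 (secondary)}
\keywords{symplectic and orthogonal group, unitary dual, Arthur packet, intertwining operator}

\begin{abstract}
We prove that every irreducible unitary representation of $Sp(2n, \R)$ or split $SO(2n+1, \R)$ whose infinitesimal character differs from $\rho$ by a character of the maximal torus lies in an Arthur packet. We read its Arthur parameters, all of them, from the poles of standard intertwining operators. The proof applies to $p$-adic fields without change. As an application, we prove the conjecture of Vogan and Trapa that the irreducible unitary representations of $U(p,q)$ with such infinitesimal characters are the nonzero weakly fair modules $A_{\fq}(\lambda)$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec: introduction}

Let $F$ be $\R$ or a $p$-adic field, and let $G = G_{n}$ be the group of $F$-points of $Sp(2n)$ or of split $SO(2n+1)$. Put $L_{F} = W_{F}$ if $F = \R$, and $L_{F} = W_{F} \times SL(2, \C)$ otherwise. We write $\nu_{a}$ for the $a$-dimensional irreducible representation of $SL(2, \C)$, and $\cD$ for the set of irreducible self-dual representations of $L_{F}$. So
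\[
\cD = \begin{cases}
\{1, \, \mathrm{sgn}\} \cup \{D_{a} : a \geqslant 1\}, & F = \R, \\
\{\rho \otimes \nu_{a} : \rho \text{ an irreducible self-dual representation of } W_{F}, \ a \geqslant 1\}, & F \text{ $p$-adic},
\end{cases}
\]
where $D_{a}$ is induced from the character $(z/|z|)^{a}$ of $\C^{\times}$. A {\bf block} of {\bf height} $b$ is a representation $\delta[b] = \delta \otimes \nu_{b}$ of $L_{F} \times SL(2, \C)$ with $\delta \in \cD$. It is {\bf good} if it has the type of the dual group (orthogonal for $Sp(2n)$, symplectic for $SO(2n+1)$), and {\bf bad} otherwise. An Arthur parameter $\psi$ of $G$ has good parity if it is a sum of good blocks. Arthur \cite{Art13} attaches to $\psi$ a finite multi-set $\Pi_{\psi}$ of irreducible unitary representations of $G$, the Arthur packet.

An irreducible representation $\pi$ of $G$ has {\bf good parity} if its Langlands parameter $\phi_{\pi}$ is a sum of representations $\delta|\cdot|^{x}$ with $\delta \in \cD$, $2x \in \Z$ and $\delta[2|x|+1]$ good. When $F = \R$, this says that the infinitesimal character of $\pi$ lies in $\Z^{n}$ for $Sp(2n)$, and in $(\Z + \frac{1}{2})^{n}$ for $SO(2n+1)$. It may be arbitrarily singular.

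For $p$-adic $F$ the packets are well understood. M{\oe}glin constructed their members by means of Jacquet functors (see \cite{Moe11a}), Xu \cite{Xu} gave a procedure deciding which of her representations are nonzero, and Atobe \cite{Ato22} recast both in terms of extended multi-segments. On this basis Atobe \cite{Ato23} and Hazeltine, Liu and Lo \cite{HLL} found algorithms listing the packets that contain a given representation. This line of work led to the following theorem, which was conjectured in \cite{HJLLZ} as a refinement of a conjecture of Tadi\'c \cite{Tad22}.

\begin{theorem}[Atobe--M\'inguez \cite{AM}]
\label{thm: AM}
Suppose $F$ is $p$-adic. An irreducible representation of good parity is unitary if and only if it lies in an Arthur packet.
\end{theorem}

Over $\C$, the whole unitary dual of the classical groups was determined by Barbasch \cite{Bar}. Over $\R$, Salamanca-Riba \cite{SR} showed that a unitary representation with regular integral infinitesimal character is a module $A_{\fq}(\lambda)$. Her method needs regularity, and the proof of Theorem~\ref{thm: AM} needs the combinatorics of $p$-adic Jacquet modules. This leaves the following question.

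\begin{question}
\label{que: main}
Which representations of good parity of a real classical group are unitary, and in which Arthur packets do they lie?
\end{question}

We answer it for the groups $G_{n}$. Let $\vartheta = D_{1}$ if $F = \R$, and $\vartheta = \nu_{2}$ otherwise. For $\delta \in \cD$, the representation $\delta \otimes \vartheta$ is a sum of distinct elements $\delta'$ of $\cD$, and we write $\delta' \sim \delta$ for these. This relation is symmetric. We view $\delta$ also as a discrete series representation of a general linear group, and for $x \geqslant 0$ we let $o(\delta, x; \pi)$ be the order of the pole at $s = x$ of the standard intertwining operator
\[
\delta|\cdot|^{s} \rtimes \pi \longrightarrow \delta|\cdot|^{-s} \rtimes \pi.
\]

\begin{theorem}[cf. Section~\ref{sec: procedure}]
\label{thm: main}
An irreducible representation $\pi$ of $G$ of good parity is unitary if and only if it lies in an Arthur packet. If it is unitary, then the integers
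\begin{align}
\label{eq: multiplicity}
m_{\pi}(\delta[b]) = o\Big(\delta, \frac{b-1}{2}; \pi\Big) + o\Big(\delta, \frac{b+1}{2}; \pi\Big) - \sum_{\delta' \sim \delta} o\Big(\delta', \frac{b}{2}; \pi\Big)
\end{align}
are the multiplicities of the good blocks in an Arthur parameter $\psi(\pi)$ of good parity, and $\pi \in \Pi_{\psi(\pi)}$.
\end{theorem}

The remaining parameters of $\pi$ are governed by the bad blocks. For $U = \delta[c]$, put
\[
U^{+} = \delta[c+1], \qquad U^{-} = \delta[c-1], \qquad U^{\flat} = U^{+} \oplus U^{-}, \qquad U^{\natural} = \bigoplus_{\delta' \sim \delta} \delta'[c], \qquad T_{U} = U^{\flat} - U^{\natural},
\]
with $\delta[0] = 0$. If $U$ is bad, then $T_{U}$ is an integral combination of good blocks. We regard $U$ as a Speh representation, and we call $\pi$ {\bf inert} at $U$ if the leading Laurent coefficient at $s = 1/2$ of the standard intertwining operator $U|\cdot|^{s} \rtimes \pi \to U|\cdot|^{-s} \rtimes \pi$ is bijective.

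\begin{theorem}[cf. Section~\ref{sec: procedure}]
\label{thm: all parameters}
Let $\pi$ be irreducible and unitary, let $\psi$ be an Arthur parameter, and suppose both have good parity. Then $\pi \in \Pi_{\psi}$ if and only if
\[
\psi = \psi(\pi) + \sum_{U \in J} T_{U}
\]
for a finite set $J$ of bad blocks at which $\pi$ is inert.
\end{theorem}

For $p$-adic $F$, these theorems give a new proof of Theorem~\ref{thm: AM} and an intrinsic form of the results of \cite{Ato23} and \cite{HLL}. Their main interest is the case $F = \R$, where to our knowledge both are new. Through cohomological induction, the real case also settles the conjecture of Vogan recorded by Trapa in \cite[Conjecture 1.1]{Tra}.

\begin{theorem}[cf. Appendix~\ref{sec: unitary group}]
\label{thm: unitary group}
Every irreducible unitary representation of $U(p,q)$ with infinitesimal character in $\rho + \Z^{p+q}$ is a module $A_{\fq}(\lambda)$ in the weakly fair range.
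\end{theorem}

In the proof, orders of poles take over the role of Jacquet functors. The orders are controlled by the end of the complementary series $U|\cdot|^{1/2} \times U|\cdot|^{-1/2}$, whose two constituents are $U^{\flat}$ and $U^{\natural}$. On the side of unitary representations, this gives our key estimate: the Jantzen filtration of $U|\cdot|^{1/2} \rtimes \pi$ lives in two consecutive degrees (Theorem~\ref{thm: two layers}). On the side of packets, it gives a character identity (Lemma~\ref{lemma: identity}), from which we derive two operations, ``Raise'' and ``Exchange''. An induction on the Langlands data then joins the two sides.

Several steps have $p$-adic antecedents. The lower bound in Theorem~\ref{thm: bounds} corresponds to M{\oe}glin's holomorphy theorem \cite{Moe10}. ``Raise'' corresponds to her description of the images of intertwining operators \cite{Moe11b} and to the operation ``Expand'' of \cite{Xu}, and ``Exchange'' corresponds to the union-intersection of \cite{Ato22}, \cite{Ato23} and \cite{HLL}. The idea of exploiting unitarity through the semisimplicity of induction from Speh representations is taken from \cite{AM}. Lemma~\ref{lemma: support}(1) and Proposition~\ref{prop: socle} are modelled on arguments of Kang, Kashiwara, Kim and Oh \cite{KKKO} and of Lapid and M\'inguez \cite{LM}.

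We use the local theorems of \cite{Art13}, in the form (A1)--(A3) below. Our results share their status: by \cite{AGIKMS}, they depend on nothing unproved beyond the twisted weighted fundamental lemma.

\section{Conventions}
\label{sec: convention}

We fix one of the two series of groups $G_{n}$ and let $n \geqslant 0$ vary. Representations are smooth of finite length. For $F = \R$ they are Casselman--Wallach representations, and tensor products are completed. The letters $X, Y, Z$ denote representations of general linear groups, and $\Sigma, \Pi, \pi$ denote representations of the groups $G_{n}$. We put $X_{s} = X|\det|^{s}$, and write $X^{\theta}$ for the twist of $X$ by the inverse transpose. Normalized parabolic induction is written $X \times Y$ and $X \rtimes \Sigma$, and $X^{j}$ is a $j$-fold product. In the Grothendieck group, the operators $X \rtimes (\cdot)$ commute and $X \rtimes \Sigma = X^{\theta} \rtimes \Sigma$. An irreducible summand of a unitary representation is called a {\bf component}.

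A block $\delta[b]$ also denotes the Langlands quotient of $\delta_{(b-1)/2} \times \cdots \times \delta_{-(b-1)/2}$, and a sum of blocks denotes the corresponding product, which is irreducible and unitary. We use $\sigma$ for good blocks and $U, V$ for bad blocks. A {\bf virtual parameter} $\psi$ is a finite integral combination of good blocks, and $\phi_{\psi}$ is the same combination of their Langlands parameters. It is {\bf effective} if its coefficients are nonnegative. From now on all Arthur parameters have good parity. Since $T_{U}$ has dimension zero and trivial determinant, an effective virtual parameter is an Arthur parameter as soon as it is congruent, modulo the $T_{U}$, to a virtual parameter with the right dimension and determinant. We write $T_{J} = \sum_{U \in J} T_{U}$. The condition $U^{-} \subseteq \psi$ is regarded as true if $U^{-} = 0$.

Let $X$ and $\pi$ be irreducible. A constituent of $X \rtimes \pi$ is {\bf leading} if its Langlands parameter is $\phi_{X} \oplus \phi_{\pi} \oplus \phi_{X}^{\vee}$. By the Langlands classification, leading constituents exist, and the other constituents have Langlands exponents of smaller Euclidean norm. For fixed $X$, a leading constituent determines $\pi$: it determines $\phi_{\pi}$, and the character of the component group attached to its tempered part restricts to the one attached to $\pi$. By looking at terms of maximal norm, one deduces that
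\begin{align}
\label{eq: cancellation}
X \rtimes (\cdot) \text{ is injective on the Grothendieck group.}
\end{align}

Let $\cS_{\psi}$ be the component group of the centralizer of an Arthur parameter $\psi$ in $O(2n+1, \C)$ or $Sp(2n, \C)$, and let $s_{\psi}$ be the image of $-1 \in SL(2, \C)$. Each $\pi \in \Pi_{\psi}$ carries a character $\langle \cdot, \pi \rangle$ of $\cS_{\psi}$ that is trivial on $-1$. The following is contained in \cite[Theorem 2.2.1, Proposition 2.4.3]{Art13}.

\begin{enumerate}
\item[(A1)] If $\psi$ has only blocks of height one, then $\Pi_{\psi}$ is the tempered $L$-packet. In general, let $s$ be an element of square one centralizing $\psi$, with eigenspaces $\psi_{+}, \psi_{-}$. Then $\sum_{\pi \in \Pi_{\psi}} \langle s_{\psi}s, \pi \rangle \pi$ is the endoscopic transfer of $\Theta_{\psi_{+}} \otimes \Theta_{\psi_{-}}$. Here $\Theta_{\psi_{\pm}}$ is the stable distribution whose twisted transfer is the Whittaker normalized twisted character of the representation $\psi_{\pm}$ of a general linear group.

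\item[(A2)] The multi-set $\Pi_{\psi + 2\sigma}$ consists of the components of $\sigma \rtimes \pi$ for $\pi \in \Pi_{\psi}$.
\end{enumerate}

\section{Parabolic induction and intertwining operators}
\label{sec: operators}

We denote the standard intertwining operators by
\[
M(X_{s}, Y): X_{s} \times Y \to Y \times X_{s}, \qquad M(X_{s}, \Sigma): X_{s} \rtimes \Sigma \to X^{\theta}_{-s} \rtimes \Sigma.
\]
In the compact picture they are meromorphic in $s$. They never vanish, and they are functorial in both arguments. The order of such a family at a point is the exponent of its leading Laurent term. Up to nonzero constants, which we ignore,
\begin{align}
M(X, Y \rtimes \Sigma) & = M(Y, X^{\theta}) \circ \big(Y \rtimes M(X, \Sigma)\big) \circ M(X, Y), \label{eq: factor 1} \\
M(X \times Y, \Sigma) & = \big(Y^{\theta} \rtimes M(X, \Sigma)\big) \circ M(X, Y^{\theta}) \circ \big(X \rtimes M(Y, \Sigma)\big). \label{eq: factor 2}
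\end{align}

For a virtual representation $\phi$ of $L_{F}$, put $r(\phi) = L(0, \phi)/L(1, \phi)$. For irreducible $X, Y$ and a virtual parameter $\psi$, we set $r_{\psi}(X) = r(\phi_{X} \otimes \phi_{\psi})$ and
\[
R(X, Y) = r(\phi_{X} \otimes \phi_{Y}^{\vee})^{-1} M(X, Y), \qquad
R_{\psi}(X, \Sigma) = r_{\psi}(X)^{-1} \, r(\varrho \circ \phi_{X})^{-1} M(X, \Sigma),
\]
where $\varrho = \wedge^{2}$ for $Sp(2n)$ and $\varrho = \mathrm{Sym}^{2}$ for $SO(2n+1)$. The product $R(Y, X_{s})R(X_{s}, Y)$ is a nonzero constant. We say $\psi$ is {\bf compatible} with $\Sigma$ if $R_{\psi}(X^{\theta}_{-s}, \Sigma) R_{\psi}(X_{s}, \Sigma)$ is a nonzero constant for every irreducible $X$.

If $\phi_{Y} + \phi_{Y}^{\vee} = \phi_{\eta}$, then \eqref{eq: factor 1} holds for the normalized operators, with $\psi + \eta$ on the left and $\psi$ on the right. So if $\psi$ is compatible with $\Sigma$, then $\psi + \eta$ is compatible with all subquotients of $Y \rtimes \Sigma$. For irreducible $\Sigma$, compatibility of $\psi + \eta$ with one nonzero subquotient implies the converse. Note that $\eta = 2\sigma$ for $Y = \sigma$, and $\eta = U^{\flat}$ for $Y = U_{1/2}$.

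Suppose $\pi$ is irreducible and unitary, and $\psi$ is compatible with $\pi$. For imaginary $s$, the operator $R_{\psi}(\sigma_{s}, \pi)$ is a fixed multiple of a unitary operator. Hence it is holomorphic and bijective at $s = 0$. We call $\pi$ {\bf $\sigma$-scalar} if its value there is a scalar. We need \cite[Proposition 2.3.1]{Art13} and one consequence of the local intertwining relation \cite[Theorem 2.4.1]{Art13}.

\begin{enumerate}
\item[(A3)] If $\phi_{\psi} = \phi_{\pi}$, or if $\pi \in \Pi_{\psi}$, then $\psi$ is compatible with $\pi$. If $\pi \in \Pi_{\psi}$ and $\sigma \subseteq \psi$, then $\pi$ is $\sigma$-scalar.
\end{enumerate}

Since $\delta_{x} + \delta_{-x}$ is the Langlands parameter of $\delta[2x+1] - \delta[2x-1]$, every irreducible representation of good parity has a compatible virtual parameter.

\subsection{General linear groups}

We quote three facts, valid for all $\delta, \delta' \in \cD$.

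\begin{enumerate}
\item[(G1)] The operator $R(\delta[b]_{s}, \delta'[b'])$ is holomorphic for $\mathrm{Re}\, s > -1 - |b - b'|/2$. Hence it is bijective for $|\mathrm{Re}\, s| < 1 + |b - b'|/2$. It is a scalar at $s = 0$ if the two blocks coincide.

\item[(G2)] For fixed $\delta'$ and $x \in \R$, the operator $M(\delta_{s}, \delta')$ is holomorphic at $s = x$ for all but finitely many $\delta$.

\item[(G3)] For any block $U$, good or bad, $U_{1/2} \times U_{-1/2}$ has length two, with constituents $U^{\flat}$ and $U^{\natural}$.
\end{enumerate}

The first two follow from the criterion in terms of linked segments in \cite[I.6.3]{MW}. For the third, see \cite{Tad15} if $F$ is $p$-adic, \cite[Section 14]{BR} if $\delta = D_{a}$, and \cite{Sah}, \cite{HL} if $\delta$ is a character of $\R^{\times}$.

For $U = \delta[c]$, let $o_{\psi}(U) = -\ord_{s = c/2} r_{\psi}(\delta_{s})$. This is additive in $\psi$, and
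\begin{align}
\label{eq: normalizing factor}
r_{\delta'[b]}(\delta_{s}) = L\big(s - \tfrac{b-1}{2}, \delta \otimes \delta'\big) \big/ L\big(s + \tfrac{b+1}{2}, \delta \otimes \delta'\big).
\end{align}
So $U^{+}$ contributes $1$ to $o_{\psi}(U)$, and every other block of height at most $c + 1$ contributes $0$.

\begin{lemma}
\label{lemma: T}
Let $[U = V]$ be $1$ if $U = V$, and $0$ otherwise.
\begin{enumerate}
\item Adding $T_{V}$ to a virtual parameter preserves compatibility, and $r_{T_{V}}(\sigma_{s})$ has order $0$ at $s = 0$.
\item We have $o_{T_{V}}(U) = -\ord_{s = 1/2} r_{T_{V}}(U_{s}) = [U = V]$.
\item For every $\psi$, the virtual parameter $\psi^{t} = \psi - \sum_{U} o_{\psi}(U) T_{U}$ involves only blocks of height one. It is the same for all $\psi$ compatible with a given nonzero representation.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The scalar $M(Y, X_{s}) M(X_{s}, Y)$ is the same for the two constituents $Y$ of $V_{1/2} \times V_{-1/2}$. So $r_{T_{V}}(X_{s}) \, r_{T_{V}}(X^{\theta}_{-s})$ is constant, which gives both claims.

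(2) Write $U = \delta[c]$, $V = \delta'[c']$ and $z = s - (c'-1)/2$. By \eqref{eq: normalizing factor}, for $s > 0$ the function $r_{T_{V}}(\delta_{s})$ has the same order as the product of
\[
L(z - \tfrac{1}{2}, \xi) \, L(z + \tfrac{1}{2}, \xi) \big/ L(z, \xi \otimes \vartheta)
\]
over the irreducible summands $\xi$ of $\delta \otimes \delta'$. The explicit $L$-factors show that this quotient has no real zero or pole if $\xi \neq 1$. If $\xi = 1$, it has a simple pole at $z = 1/2$ and no other real zero or pole. This computes $o_{T_{V}}(U)$. The second equality follows from (1), because $r_{T_{V}}(U_{1/2 + t}) = r_{T_{V}}(\delta_{c/2 + t}) \, r_{T_{V}}(U^{-}_{t})$.

(3) By induction on the height, $\psi$ is congruent modulo the $T_{U}$ to some $\sum n_{\delta} \delta[1]$. The functions $o_{\delta[1]}$ vanish, so (2) identifies the coefficients of the $T_{U}$. If $\psi$ is compatible with $\Sigma$ and $\delta[1]$ is good, then $M(\delta_{-s}, \Sigma) M(\delta_{s}, \Sigma)$ has order $-2n_{\delta}$ at $s = 0$.
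\end{proof}

\begin{lemma}
\label{lemma: distance one}
The operator $R(V_{1/2 + t}, U_{-1/2})$ is holomorphic and nonzero at $t = 0$. It is bijective there if $V \neq U$, and its inverse has a simple pole if $V = U$.
\end{lemma}

\begin{proof}
Holomorphy is (G1). Compose the operator with $R(V_{1/2 + t}, U_{1/2})$, which is bijective at $t = 0$. The result is $M(V_{1/2 + t}, U_{1/2} \times U_{-1/2})$ divided by $r_{U^{\flat}}(V_{1/2+t})$. By (G3) it is block triangular. By Lemma~\ref{lemma: T}, its diagonal blocks are $R(V_{1/2+t}, U^{\flat})$ and a unit times $t^{[U = V]} R(V_{1/2+t}, U^{\natural})$. Both of these operators $R$ are bijective at $t = 0$ by (G1).
\end{proof}

\subsection{Restriction to subrepresentations}

In \eqref{eq: factor 1} and \eqref{eq: factor 2}, the product of the leading coefficients may vanish on a given subrepresentation. The next lemma will rule this out in the cases we need.

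Let $X, Y$ be representations of $GL(k), GL(l)$, and let $H$ be the classical group acting on $X \rtimes \pi$. Restriction of functions to $H$ maps $Y \rtimes (X_{s} \rtimes \pi)$ to $Y \otimes (X_{s} \rtimes \pi)$. The group $H$ is attached to the space $D^{\perp}/D$, where $D$ is the standard isotropic subspace of dimension $l$. Elements of $X_{s} \rtimes (Y \rtimes \pi)$ are sections of a bundle over the variety of isotropic subspaces $C$ of dimension $k$. Let $\Omega$ be the open subset defined by $C \cap D = 0$.

\begin{lemma}
\label{lemma: support}
Suppose $X$ and $\pi$ are irreducible, and $\Pi' \subsetneq X \rtimes \pi$ is a subrepresentation.
\begin{enumerate}
\item If $Z \subseteq Y \times X$ is a nonzero subrepresentation, then $f|_{H} \notin Y \otimes \Pi'$ for some $f \in Z \rtimes \pi$.
\item If $f$ is supported in $\Omega$, then $J_{s}f := (M(X_{s}, Y)f)|_{H}$ is entire in $s$. If $\Pi \subseteq Y \rtimes \pi$ is a nonzero subrepresentation, then $J_{0}f \notin Y \otimes \Pi'$ for some $f \in X \rtimes \Pi$ supported in $\Omega$.
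\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal{G}$ be the variety of isotropic subspaces of dimension $k$ in $D^{\perp}/D$. We claim that a nonzero subspace $E$ of $Y \otimes (X \rtimes \pi)$, stable under $H$ and under multiplication by $C^{\infty}(\mathcal{G})$, cannot lie in $Y \otimes \Pi'$. After applying a linear form on $Y$, we may suppose $0 \neq E \subseteq \Pi'$. Take $f^{\vee} \neq 0$ in $X^{\vee} \rtimes \pi^{\vee}$ orthogonal to $\Pi'$. Stability under $C^{\infty}(\mathcal{G})$ gives $\langle f(g), f^{\vee}(g) \rangle = 0$ for all $f \in E$ and $g \in H$. For each $g$ the values $f(g)$ are dense in the irreducible representation $X \otimes \pi$. So $f^{\vee} = 0$, a contradiction.

For (1), take $E = (Z \rtimes \pi)|_{H}$. It is stable under $C^{\infty}(\mathcal{G})$, because $\mathcal{G}$ is a closed submanifold of the variety of isotropic subspaces of dimension $k + l$.

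For (2), let $O = \{C \in \Omega : C \subseteq D^{\perp}\}$, which is closed in $\Omega$, and let $p: O \to \mathcal{G}$ send $C$ to $(C + D)/D$. The integral defining $J_{s}f$ at a point of $H$ runs over the fibre of $p$ above the corresponding point of $\mathcal{G}$. If $f$ is supported in $\Omega$, the integrand has compact support, so $J_{s}f$ is entire. Let $E$ consist of the $J_{0}f$ for $f \in X \rtimes \Pi$ supported in $\Omega$. It is stable under $H$, which preserves $\Omega$. It is stable under $\varphi \in C^{\infty}(\mathcal{G})$, since we can multiply $f$ by an extension of $\varphi \circ p$ to $\Omega$. Finally, evaluation $\Pi \to Y \otimes \pi$ is nonzero, so $J_{0}f \neq 0$ for a suitable $f$ concentrated near a point of $O$.
\end{proof}

Taking for $\Pi'$ the kernel of the leading coefficient of $M(X_{s}, \pi)$, we obtain the following.

\begin{corollary}
\label{cor: order}
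In the situation of Lemma~\ref{lemma: support}, the restriction of $Y \rtimes M(X_{s}, \pi)$ to the space $Z \rtimes \pi$ has the same order at $s = 0$ as $M(X_{s}, \pi)$. If $M(X_{s}, Y)$ is holomorphic at $s = 0$, the same holds for the restriction of $(Y \rtimes M(X_{s}, \pi)) \circ M(X_{s}, Y)$ to $X_{s} \rtimes \Pi$.
\end{corollary}

\subsection{The parameter of a representation}

Let $\pi$ be irreducible and let $\psi$ be compatible with it. For $U = \delta[c]$, put
\[
o(U, \pi) = o(\delta, c/2; \pi), \qquad \kappa_{\psi}(U, \pi) = \ord_{s = c/2} R_{\psi}(\delta_{s}, \pi) = o_{\psi}(U) - o(U, \pi).
\]
Let $e(\pi) \geqslant 0$ be the largest exponent in $\phi_{\pi}$. Applying \eqref{eq: factor 1} to the standard module of $\pi$, we see that $o(U, \pi) = 0$ if $c > 2e(\pi)$. By (G2), it is also zero for all but finitely many of the other $U$. So we can define
\begin{align}
\label{eq: parameter}
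\psi(\pi) = \psi - \sum_{U} \kappa_{\psi}(U, \pi) \, T_{U} = \psi^{t} + \sum_{U} o(U, \pi) \, T_{U}.
\end{align}
By Lemma~\ref{lemma: T}, this is the unique compatible virtual parameter for which all $\kappa$ vanish.

\begin{proposition}
\label{prop: effective}
Suppose $R_{\psi}(\delta_{s}, \pi)$ is holomorphic at $s = 0$ whenever $\delta[1]$ is good, as is the case if $\pi$ is unitary. Then $\psi(\pi)$ is effective, and its coefficients are given by \eqref{eq: multiplicity}.
\end{proposition}

\begin{proof}
By compatibility, $R_{\psi^{t}}(\delta_{s}, \pi)$ has order exactly $0$ at $s = 0$. So the coefficient of $\delta[1]$ in $\psi^{t}$ is $o(\delta, 0; \pi)$, and \eqref{eq: multiplicity} follows from \eqref{eq: parameter}.

Let $Z = \times_{\delta' \sim \delta} \, \delta'$. By (G3), $Z_{b/2}$ is a constituent of $\delta_{(b+1)/2} \times \delta_{(b-1)/2}$. For this product, the middle factor of \eqref{eq: factor 2} is given by a convergent integral. So the pole of $M(Z_{s}, \pi)$ at $b/2$ has order at most $o(\delta, \frac{b+1}{2}; \pi) + o(\delta, \frac{b-1}{2}; \pi)$.

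On the other hand, this pole has order exactly $\sum_{\delta' \sim \delta} o(\delta', \frac{b}{2}; \pi)$. To see this, write $Z = \delta' \times Z'$ and use \eqref{eq: factor 2} again. The leading coefficient of the right-hand factor has image $\delta'_{b/2} \rtimes \Pi$ with $\Pi \neq 0$, and the middle factor is holomorphic. So the orders add by Corollary~\ref{cor: order}, and we conclude by induction on the number of factors.
\end{proof}

\section{Some irreducibility results}
\label{sec: irreducibility}

We fix a bad block $U = \delta[c]$ and put $\delta_{\pm} = \delta_{\pm c/2}$. For any $\Sigma \neq 0$, let $\omega(\Sigma)$ be the order of the pole of $M(\delta_{s}, \Sigma)$ at $s = c/2$. It does not increase on passing to a subquotient.

\begin{proposition}
\label{prop: socle}
For irreducible $\pi$, the representation $\delta_{-} \rtimes \pi$ has a unique irreducible subrepresentation $\sF\pi$. It is the image of the leading coefficient $M^{*}$ of $M(\delta_{s}, \pi)$ at $s = c/2$. We have $\omega(\sF\pi) = \omega(\pi) + 1$, and $\omega \leqslant \omega(\pi)$ on the remaining composition factors.
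\end{proposition}

\begin{proof}
The operator $M(\delta_{t}, \delta)$ has a simple pole with scalar residue at $t = 0$. By \eqref{eq: factor 1}, $\omega(\delta_{-} \rtimes \pi) \leqslant \omega(\pi) + 1$, and the Laurent coefficient of that order is a nonzero multiple of
\[
(\delta_{-} \rtimes M^{*}) \circ M(\delta_{+}, \delta_{-}).
\]
Let $\Pi \subseteq \delta_{-} \rtimes \pi$ be a nonzero subrepresentation. By functoriality, this coefficient maps $\delta_{+} \rtimes \Pi$ into $\delta_{-} \rtimes \Pi$. So $J_{0}f \in \delta_{-} \otimes (M^{*})^{-1}(\Pi)$ for all $f$ as in Lemma~\ref{lemma: support}(2), and that lemma shows $\operatorname{Im} M^{*} \subseteq \Pi$. This proves the first two claims. The coefficient is nonzero on $\delta_{+} \rtimes \Pi$ by Corollary~\ref{cor: order}, so $\omega(\sF\pi) = \omega(\pi) + 1$.

The corresponding coefficient of $M(\delta_{s}, \delta_{+} \rtimes \pi)$ is a multiple of $M(\delta_{+}, \delta_{-}) \circ (\delta_{+} \rtimes M^{*})$. It vanishes on $\delta_{+} \rtimes \ker M^{*}$, which gives the last claim.
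\end{proof}

Let $\deg Y$ be the sum of the orders of the poles of $M(\delta_{s}, Y)$ and $M(Y, \delta_{-s})$ at $c/2$. By \eqref{eq: factor 1}, $\omega(Y \rtimes \Sigma) \leqslant \omega(\Sigma) + \deg Y$. By (G1) and \eqref{eq: normalizing factor}, the representations
\[
\delta_{+}, \quad U^{-}, \quad U_{1/2}, \quad U^{+}
\]
have degrees $1, 0, 1, 2$. Each such $Y$ defines an operator on the Grothendieck group, which sends an irreducible $\pi$ to the sum of the composition factors of $Y \rtimes \pi$ with $\omega = \omega(\pi) + \deg Y$. We call these four operators $\sF, \sS, \sU, \sN$; the first agrees with Proposition~\ref{prop: socle}. They commute, as they are induced by commuting filtered operators on the associated graded group.

\begin{lemma}
\label{lemma: graded}
$\sU = \sF\sS$ and $\sN = \sF^{2}\sS$.
\end{lemma}

\begin{proof}
By the Langlands classification, $M(\delta_{+}, U^{-})$ has image $U_{1/2}$ and $M(U_{1/2}, \delta_{-})$ has image $U^{+}$. Call their kernels $Z$ and $Z'$. The residue of $M(\delta_{s}, \delta_{+} \times U^{-})$ is a multiple of $\delta_{+} \times M(\delta_{+}, U^{-})$, so $Z$ is zero or has degree $0$. The residue of $M(U_{1/2} \times \delta_{-}, \delta_{-s})$ is a multiple of $M(U_{1/2}, \delta_{-}) \times \delta_{-}$, so $\deg Z' \leqslant 1$. Therefore $\sF\sS = \sU$ and $\sU\sF = \sN$.
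\end{proof}

In the rest of this section, $\pi$ is irreducible and unitary, with a compatible virtual parameter. We note two consequences of \eqref{eq: factor 1} and (G1). If $\pi$ is $\sigma$-scalar, so is every component of $\sigma' \rtimes \pi$. Moreover, every component of $\sigma \rtimes \pi$ is $\sigma$-scalar, since it embeds in an eigenspace of $R_{\psi}(\sigma, \pi)$.

\begin{lemma}
\label{lemma: components}
\leavevmode
\begin{enumerate}
\item If $\sigma \subseteq U^{\natural}$, then $\omega(\Pi) = \omega(\pi)$ for every component $\Pi$ of $\sigma \rtimes \pi$.
\item If $\pi$ is $U^{+}$-scalar, then $\omega(\Pi) = \omega(\pi) + 2$ for every component $\Pi$ of $U^{+} \rtimes \pi$. That is, $U^{+} \rtimes \pi = \sN\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both $M(\delta_{s}, \sigma)$ and $M(\sigma, \delta_{-s})$ are holomorphic and bijective at $c/2$. So this follows from \eqref{eq: factor 1} and Corollary~\ref{cor: order}.

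(2) Let $Y$ be the self-extension $U^{+}_{t}$ of $U^{+}$ over $\C[t]/(t^{2})$. After scaling, $R_{\psi}(U^{+}_{t}, \pi) \equiv 1 + tR_{1}$ modulo $t^{2}$. Since this operator intertwines the actions for $t$ and $-t$, the map $\lambda = 1 - tR_{1}/2$ is an equivariant section of $Y \rtimes \pi \to U^{+} \rtimes \pi$. So we may compute $\omega(\Pi)$ on $\lambda(\Pi) \subseteq Y \rtimes \pi$.

By Lemma~\ref{lemma: support}(2), there is $f \in \delta_{+} \rtimes \Pi$ supported in $\Omega$ with $(1 \otimes M^{*})J_{0}f \neq 0$. Put $x = s - c/2$, and write
\[
\big(Y \rtimes M(\delta_{s}, \pi)\big) \, M(\delta_{s}, Y) \, \lambda f = g_{0} + tg_{1}.
\]
The section $\lambda f$ is also supported in $\Omega$. So $g_{1}|_{H}$ has a pole of order at most $\omega(\pi)$ at $x = 0$, while $g_{0}|_{H}$ has a pole of order exactly $\omega(\pi)$. By (G1) and \eqref{eq: normalizing factor}, the last factor $M(Y, \delta_{-s})$ in \eqref{eq: factor 1} is $(x + t)^{-1}$ times a holomorphic bijective operator. Now
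\[
(x + t)^{-1}(g_{0} + tg_{1}) = x^{-1}g_{0} + t \, (x^{-1}g_{1} - x^{-2}g_{0})
\]
has a pole of order at least $\omega(\pi) + 2$, as one sees on $H$. The opposite inequality holds because $\deg U^{+} = 2$.
\end{proof}

\begin{lemma}
\label{lemma: height one}
If $\sigma$ has height one and $\pi$ is $\sigma$-scalar, then $\sigma \rtimes \pi$ is irreducible.
\end{lemma}

\begin{proof}
In the compact picture, $R(\sigma_{s}, \sigma)$ and $R(\sigma, \sigma_{-s})$ are the same operator $B(s)$. Put $A(s) = \sigma \rtimes R_{\psi}(\sigma_{s}, \pi)$, and scale so that $A(0) = B(0) = 1$. Let $\Pi \subseteq \sigma \rtimes \pi$ be a nonzero subrepresentation. By \eqref{eq: factor 1}, $B(s)A(s)B(s)$ preserves the space $\sigma \rtimes \Pi$, and so does its derivative $2B'(0) + A'(0)$. If $f \in \sigma \rtimes \Pi$ is supported in $\Omega$, then $f|_{H} = 0$, hence $(A'(0)f)|_{H} = 0$, while $(B'(0)f)|_{H}$ is a fixed nonzero multiple of $J_{0}f$. So $J_{0}f \in \sigma \otimes \Pi$, and Lemma~\ref{lemma: support}(2) gives $\Pi = \sigma \rtimes \pi$.
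\end{proof}

For larger heights, irreducibility sets in after enough copies of the block have been added.

\begin{proposition}
\label{prop: stable irreducibility}
Suppose $\sigma$ has height $b$, and $\Pi$ is a component of $\sigma^{j} \rtimes \pi$ with $j \geqslant b$. Then $\sigma \rtimes \Pi$ is irreducible.
\end{proposition}

\begin{proof}
We use induction on $b$. For $b = 1$ this is Lemma~\ref{lemma: height one}. Otherwise choose $U$ with $\sigma = U^{+}$. Then $\Pi$ is a component of $\sigma^{j-1} \rtimes \pi_{1}$ for some $\sigma$-scalar $\pi_{1}$. By Lemmas~\ref{lemma: components} and~\ref{lemma: graded},
\[
\sigma^{j-1} \rtimes \pi_{1} = \sN^{j-1}\pi_{1} = \sF^{2j-2}\sS^{j-1}\pi_{1}.
\]
So $\Pi = \sF^{2j-2}\Pi_{1}$ for a component $\Pi_{1}$ of $(U^{-})^{j-1} \rtimes \pi_{1}$, and $\sigma \rtimes \Pi = \sN\Pi = \sF^{2j}\sS\Pi_{1}$. The representation $U^{-} \rtimes \Pi_{1}$ is irreducible, trivially if $b = 2$ and by induction otherwise. As $\sF$ preserves irreducibility, $\sigma \rtimes \Pi$ has length at most one.
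\end{proof}

\section{Jantzen filtration: basic case and generalization}
\label{sec: basic}

We keep a bad block $U = \delta[c]$ fixed. Let $\psi$ be compatible with $\Sigma \neq 0$, and put $A(t) = R_{\psi}(U_{1/2 + t}, \Sigma)$. The $j$-th term of the Jantzen filtration of $U_{1/2} \rtimes \Sigma$ consists of the values $f(0)$ of holomorphic families with $A(t)f(t) = O(t^{j})$. (For $F = \R$, we define it on vectors finite under a maximal compact subgroup and take closures.) Let $\cL_{j}\Sigma$ be the graded pieces, and let
\[
I_{\psi}(U, \Sigma) = [\, k_{\psi}(U, \Sigma), \, h_{\psi}(U, \Sigma) \,]
\]
be the smallest interval containing all $j$ with $\cL_{j}\Sigma \neq 0$. So $k$ is the order of $R_{\psi}(U_{s}, \Sigma)$ at $s = 1/2$, and $-h$ is its order at $s = -1/2$. The representation $\Sigma$ is inert at $U$ if and only if $k = h$.

We drop $U$ and $\psi$ from the notation when they are understood. Unless we say otherwise, subquotients of $\sigma \rtimes \Sigma$ are normalized by $\psi + 2\sigma$, and those of $V_{1/2} \rtimes \Sigma$ by $\psi + V^{\flat}$.

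\begin{lemma}
\label{lemma: formal}
\leavevmode
\begin{enumerate}
\item Adding $T_{V}$ to $\psi$ translates $I(\Sigma)$ by $[U = V]$.
\item If $\Sigma'$ is a nonzero subquotient of $\Sigma$, then $I(\Sigma') \subseteq I(\Sigma)$. The $\cL_{j}$ commute with direct sums.
\item Let $Y$ be a sum of good blocks, or $Y = V_{1/2}$ with $V \neq U$. Then $\cL_{j}(Y \rtimes \Sigma) \cong Y \rtimes \cL_{j}\Sigma$ and $I(Y \rtimes \Sigma) = I(\Sigma)$.
\item If $I(\Sigma) = \{k\}$, then $I(U_{1/2} \rtimes \Sigma) = [k, k+1]$. In general, if $j > k(\Sigma)$ and $\cL_{j}\Sigma \neq 0$, then $k(\cL_{j}\Sigma) > k(\Sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma~\ref{lemma: T}, and (2) is functoriality. In (3), the outer factors of \eqref{eq: factor 1} are bijective after normalization, by (G1) and Lemma~\ref{lemma: distance one}. For (4), the operator attached to $U_{1/2} \rtimes \Sigma$ is
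\[
R(U_{1/2}, U_{-1/2 - t}) \circ \big(U_{1/2} \rtimes A(t)\big) \circ R(U_{1/2 + t}, U_{1/2}).
\]
The right-hand factor is a nonzero scalar at $t = 0$, so the first claim follows from Lemma~\ref{lemma: distance one}. The coefficient of $t^{k(\Sigma)}$ vanishes on $U_{1/2} \rtimes \Sigma'$, where $\Sigma'$ is the kernel of the leading coefficient of $A(t)$. This gives the second claim.
\end{proof}

\begin{lemma}
\label{lemma: comparison}
If $\pi$ is irreducible and unitary, then $k_{\psi}(U, \pi) = \kappa_{\psi}(U, \pi) = o_{\psi}(U) - \omega(\pi)$.
\end{lemma}

\begin{proof}
We embed $U^{+}$ in $U_{-1/2} \times \delta_{+}$, and hence $(U^{+})^{\theta}$ in $\delta_{-} \times U_{1/2}$. The Langlands parameter of $U^{+}$ is the sum of those of the two factors, so \eqref{eq: factor 2} holds for the normalized operators. Inverting $R_{\psi}(U_{-1/2 + t}, \pi)$, we get the following identity on $U^{+}_{t} \rtimes \pi$:
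\[
\big(\delta_{-c/2 - t} \rtimes R_{\psi}(U_{1/2 - t}, \pi)\big) \circ R_{\psi}(U^{+}_{t}, \pi)
= R(U_{-1/2 + t}, \delta_{-c/2 - t}) \circ \big(U_{-1/2 + t} \rtimes R_{\psi}(\delta_{c/2 + t}, \pi)\big).
\]
At $t = 0$, the operator $R_{\psi}(U^{+}_{t}, \pi)$ is bijective by unitarity, and $R(U_{-1/2 + t}, \delta_{-c/2 - t})$ is bijective by (G1). By Corollary~\ref{cor: order}, the left side has order $k$ and the right side has order $\kappa$.
\end{proof}

In the {\bf basic case}, $\pi$ is {\bf saturated}: the representation $Y \rtimes \pi$ is irreducible for every $Y$ built from the blocks of $U^{\flat} \oplus U^{\natural}$, with arbitrary multiplicities. We do not require $\pi$ to be unitary here.

\begin{lemma}
\label{lemma: basic}
Suppose $\pi$ is saturated, and put $k = k(\pi)$. Then each nonzero $\cL_{j}\pi$ is saturated, and one of the following holds.
\begin{enumerate}
\item $I(\pi) = \{k\}$ and $I(\cL_{k}\pi) = [k, k+1]$.
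\item $I(\pi) = [k, k+1]$, $I(\cL_{k}\pi) = \{k\}$ and $I(\cL_{k+1}\pi) = \{k+2\}$.
\end{enumerate}
In particular, $I(\cL_{j}\pi) \subseteq [j, j+1]$.
\end{lemma}

\begin{proof}
By (G3), $U_{1/2} \rtimes (U_{1/2} \rtimes \pi)$ has exactly two composition factors, $U^{\flat} \rtimes \pi$ and $U^{\natural} \rtimes \pi$. With respect to $\psi + 2U^{\flat}$, their intervals are $I(\pi)$ and $I(\pi) + 2$, by Lemma~\ref{lemma: formal}. In particular $U_{1/2} \rtimes \pi$ has length at most two. If it is irreducible, then $\pi$ is inert, and we are in case (1).

Otherwise, we can number its composition factors so that $U_{1/2} \rtimes \Sigma_{1} \cong U^{\flat} \rtimes \pi$ and $U_{1/2} \rtimes \Sigma_{2} \cong U^{\natural} \rtimes \pi$. These are irreducible, so $I(\Sigma_{i}) = \{k_{i}\}$ for some $k_{i}$. Lemma~\ref{lemma: formal}(4) gives
\[
I(\pi) = [k_{1}, k_{1} + 1], \qquad I(\pi) + 2 = [k_{2}, k_{2} + 1].
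\]
So $k_{1} = k$ and $k_{2} = k+2$, and $\Sigma_{1}, \Sigma_{2}$ are the two graded pieces. By the second part of Lemma~\ref{lemma: formal}(4), $\cL_{k+1}\pi = \Sigma_{2}$. This is case (2).

In both cases the nonzero graded pieces are irreducible. Applying this to the saturated representations $Y \rtimes \pi$, and using Lemma~\ref{lemma: formal}(3), we see that they are saturated.
\end{proof}

If $\pi$ is irreducible and unitary, Proposition~\ref{prop: stable irreducibility} shows that
\begin{align}
\label{eq: saturation}
Y \rtimes \pi = \bigoplus_{\alpha} \pi_{\alpha}, \quad \text{with all $\pi_{\alpha}$ saturated, for } Y = (U^{\flat} \times U^{\natural})^{c+1}.
\end{align}
The intervals $I(\pi_{\alpha})$ may vary with $\alpha$. Nevertheless the bound of the basic case survives.

\begin{theorem}
\label{thm: two layers}
If $\pi$ is irreducible and unitary, then $h(\pi) \leqslant k(\pi) + 1$.
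\end{theorem}

\begin{proof}
All components of $(U^{\natural})^{c} \rtimes \pi$ have the same $k$ as $\pi$, by Lemmas~\ref{lemma: components}(1) and~\ref{lemma: comparison}. At least one has the same $h$, by Lemma~\ref{lemma: formal}. We replace $\pi$ by this component. Then $U^{\natural} \rtimes \pi$ is irreducible by Proposition~\ref{prop: stable irreducibility}. It occurs in $U_{1/2} \rtimes (U_{1/2} \rtimes \pi)$, hence in a single $\cL_{i}\cL_{j}\pi$. By \eqref{eq: saturation} and Lemma~\ref{lemma: formal},
\[
Y \rtimes \cL_{i}\cL_{j}\pi \cong \bigoplus_{\alpha} \cL_{i}\cL_{j}\pi_{\alpha}.
\]
Each $\cL_{j}\pi_{\alpha}$ is zero or saturated, so $I(\cL_{i}\cL_{j}\pi) \subseteq [i, i+1]$ by Lemma~\ref{lemma: basic}. This interval contains that of $U^{\natural} \rtimes \pi$, which is $I(\pi) + 2$.
\end{proof}

We call an irreducible unitary $\pi$ {\bf rigid} at $U$ if it is $U^{+}$-scalar and $(U^{-})^{j} \rtimes \pi$ is irreducible for all $j$.

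\begin{proposition}
\label{prop: constituents}
Let $\pi$ be irreducible and unitary, with $k = k(\pi)$, and let $\Pi$ run over the constituents of $U_{1/2} \rtimes \pi$.
\begin{enumerate}
\item If $\pi$ is inert, then $I(\Pi) = [k, k+1]$.
\item If $\pi$ is rigid, then $k(\Pi) \in \{k, k+2\}$. If in addition $\pi$ is not inert, the value $k + 2$ occurs.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $\Pi$ occurs in $\cL_{j}\pi$. In the notation of \eqref{eq: saturation}, $Y \rtimes \Pi$ is a subquotient of the semisimple representation $\bigoplus_{\alpha} \cL_{j}\pi_{\alpha}$. So $I(\Pi)$ is the convex hull of some of the intervals $I(\cL_{j}\pi_{\alpha})$.

In case (1), all $I(\pi_{\alpha})$ equal $\{k\}$. In case (2), all $k(\pi_{\alpha})$ equal $k$. Indeed, we can induce first with the copies of $U^{-}$, which preserves irreducibility and $k$, and then apply Lemmas~\ref{lemma: components} and~\ref{lemma: comparison} to the other blocks one at a time. Both claims now follow from Lemma~\ref{lemma: basic}.
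\end{proof}

\subsection{Necessary conditions for members of a packet}
\label{subsec: necessary}

Let $\psi$ be an Arthur parameter and $\e$ a character of $\cS_{\psi}$. For $\eta = 0$, $U^{\flat}$ or $U^{\natural}$, let $\pi(\psi + \eta, \e)$ be the sum of the members of $\Pi_{\psi + \eta}$ whose character pulls back to $\e$ under $x \mapsto x \oplus 1$.

\begin{lemma}
\label{lemma: identity}
In the Grothendieck group, with a sign depending on $\e$,
\begin{align}
\label{eq: identity}
U_{1/2} \rtimes \pi(\psi, \e) \equiv \pm \, \pi(\psi + U^{\flat}, \e) \quad \text{modulo the span of } \Pi_{\psi + U^{\natural}}.
\end{align}
Each of the three sets
\[
\Pi_{\psi + U^{\flat}}, \qquad \Pi_{\psi + U^{\natural}}, \qquad \{\text{constituents of } U_{1/2} \rtimes \pi : \pi \in \Pi_{\psi}\}
\]
is contained in the union of the other two.
\end{lemma}

\begin{proof}
Given $x \in \cS_{\psi}$, represent $s_{\psi}x$ by an element $s$ of square one, with eigenspaces $\psi_{\pm}$. By (G3), $U_{1/2} \times \psi_{+} \times U_{-1/2}$ has two distinct self-dual composition factors, $\psi_{+} + U^{\flat}$ and $\psi_{+} + U^{\natural}$. Twisted transfer commutes with parabolic induction, so
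\[
U_{1/2} \rtimes \Theta_{\psi_{+}} = \alpha \, \Theta_{\psi_{+} + U^{\flat}} + \beta \, \Theta_{\psi_{+} + U^{\natural}}
\]
for some signs $\alpha, \beta$. With the Whittaker normalization, each $\Theta_{\psi'}$ is the stable standard character of $\phi_{\psi'}$ plus stable standard characters with exponents of smaller norm \cite[Section 2.2]{Art13}. Comparing the terms of largest norm gives $\alpha = 1$.

We now tensor with $\Theta_{\psi_{-}}$ and apply (A1) to $s$ and $s \oplus 1$, using that ordinary transfer also commutes with induction. For $\eta = U^{\flat}$ or $U^{\natural}$, the element $-1 \in SL(2, \C)$ acts on $\eta$ by a sign $\iota_{\eta}$. So $s_{\psi + \eta}(s \oplus 1) = x \oplus \iota_{\eta}$, which equals $\iota_{\eta}x \oplus 1$ modulo $-1$. We obtain, for all $x$,
\[
\sum_{\e} \e(x) \, U_{1/2} \rtimes \pi(\psi, \e) = \sum_{\e} \e(\iota_{U^{\flat}}x) \, \pi(\psi + U^{\flat}, \e) + \beta(x) \sum_{\e} \e(\iota_{U^{\natural}}x) \, \pi(\psi + U^{\natural}, \e).
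\]
Fourier inversion gives \eqref{eq: identity}. More generally, after dividing by $\beta(x)$ when needed, it expresses each representation in one of the three sums as a linear combination of those in the other two. These are genuine representations, so their constituents cannot cancel among themselves.
\end{proof}

\begin{theorem}
\label{thm: bounds}
If $\pi \in \Pi_{\psi}$, then $I_{\psi}(U, \pi) \subseteq [0, 1]$ for every bad block $U$.
\end{theorem}

\begin{proof}
We start with two reductions. Suppose $\psi$ contains $V^{+}$ for some $V \neq U$, and put $\psi_{1} = \psi - V^{+} + V^{-}$. By Lemma~\ref{lemma: formal}, it suffices to treat the components of $V^{-} \rtimes \pi$. They lie in $\Pi_{\psi_{1} + V^{\flat}}$ by (A2). By Lemmas~\ref{lemma: identity} and~\ref{lemma: formal}, the assertion for $\psi$ therefore follows from the assertions for $\psi_{1}$ and $\psi_{1} + V^{\natural}$. In both, $V^{+}$ has been replaced by blocks of smaller height. Secondly, if $\psi$ contains $U^{+}$ twice, we may remove both copies by (A2). These reductions terminate, and they leave two cases.

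{\bf Case 1:} all blocks of $\psi$ have height one. Then $\pi$ is tempered, so $\omega(\pi) = o_{\psi}(U) = 0$ and $k(\pi) = 0$. We conclude by Theorem~\ref{thm: two layers}. If $\psi$ has only blocks of height at most $c$, the reductions never produce $U^{+}$. So the theorem is now known for such $\psi$, and $\omega = 0$ on their packets.

{\bf Case 2:} $\psi$ contains $U^{+}$ once, and its other blocks have height at most $c$. Passing to the components of $(U^{-})^{c} \rtimes \pi$, we may assume that $\psi = \psi_{1} + U^{\flat}$, where $\psi_{1}$ has only blocks of height at most $c$. By Proposition~\ref{prop: stable irreducibility} and (A3), $\pi$ is then rigid. Lemma~\ref{lemma: identity} and Case 1 give $\omega(\pi) \leqslant 1 = o_{\psi}(U)$, so $k(\pi) \in \{0, 1\}$. If $k(\pi) = 0$, we use Theorem~\ref{thm: two layers}.

Suppose $k(\pi) = 1$ and $\pi$ is not inert. By Proposition~\ref{prop: constituents}, some constituent $\Pi$ of $U_{1/2} \rtimes \pi$ has $k(\Pi) = 3$. It is unitary by Lemma~\ref{lemma: identity}. So Lemma~\ref{lemma: comparison} gives $k(\Pi) \leqslant o_{\psi + U^{\flat}}(U) = 2$, a contradiction.
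\end{proof}

\section{Operations on packets}
\label{sec: operations}

\subsection{Raise}

Fix $U$. Let $P_{\psi}$ be the sum, with multiplicities, of the members of $\Pi_{\psi}$ with $k_{\psi}(U, \cdot) = 0$. By Theorem~\ref{thm: bounds} and Lemma~\ref{lemma: comparison}, we have $\omega \leqslant o_{\psi}(U)$ on $\Pi_{\psi}$, and $P_{\psi}$ is the part where equality holds.

\begin{proposition}
\label{prop: raise}
Suppose $U^{-} \subseteq \psi'$, and let $\psi = \psi' - U^{-} + U^{+}$. Then $\sF P_{\psi'} = P_{\psi}$.
\end{proposition}

\begin{proof}
In \eqref{eq: identity}, keep only the terms with $\omega = o_{\psi}(U) + 1$. The members of $\Pi_{\psi + U^{\natural}}$ drop out. Both sides are then effective up to the sign, so either the sign is $+$ or both are zero. Summing over $\e$ gives $\sU P_{\psi} = P_{\psi + U^{\flat}}$. Since $\psi + U^{\flat} = \psi' + 2U^{+}$, this equals $\sN P_{\psi'}$ by (A2). By Lemma~\ref{lemma: graded},
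\[
\sN P_{\psi} = \sF\sU P_{\psi} = \sF\sN P_{\psi'}.
\]
The left side is $U^{+} \rtimes P_{\psi}$, by (A3) and Lemma~\ref{lemma: components}(2).

For the right side, let $\pi' \in \Pi_{\psi'}$, and consider the Laurent coefficient of $M(\delta_{s}, U^{+} \rtimes \pi')$ of order $-\omega(\pi') - 2$ at $c/2$. By \eqref{eq: factor 1} and (G1), its image is isomorphic to $U^{+} \rtimes \sF\pi'$. Computed on the components of $U^{+} \rtimes \pi'$, its image is $\sF\sN\pi'$. Hence $U^{+} \rtimes P_{\psi} = U^{+} \rtimes \sF P_{\psi'}$, and we conclude by \eqref{eq: cancellation}.
\end{proof}

\begin{lemma}
\label{lemma: remove}
Suppose $\pi \in \Pi_{\psi}$, $k(V, \pi) = 1$, and $V^{-} \rtimes \pi$ is irreducible. Then $\Pi = V_{1/2} \rtimes \pi$ is irreducible and lies in $\Pi_{\psi + V^{\natural}}$. With respect to this parameter, $k(V, \Pi) = 0$, and $k(V', \Pi) = k(V', \pi)$ for $V' \neq V$.
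\end{lemma}

\begin{proof}
By Theorem~\ref{thm: bounds}, $\pi$ is inert at $V$. So by Proposition~\ref{prop: constituents}, every constituent of $\Pi$ has interval $[1, 2]$ at $V$, with respect to $\psi + V^{\flat}$. By Theorem~\ref{thm: bounds} and Lemma~\ref{lemma: identity}, it lies in $\Pi_{\psi + V^{\natural}}$. In particular it is unitary. Lemma~\ref{lemma: comparison} now shows that $\Pi = \sU\pi = \sF\sS\pi$, for the operators attached to $V$. This has length at most one. The values of $k$ follow from Lemma~\ref{lemma: formal}.
\end{proof}

\begin{proposition}
\label{prop: irreducibility in packets}
For $\pi \in \Pi_{\psi}$, the representation $\sigma \rtimes \pi$ is irreducible in each of the following cases:
\begin{enumerate}
\item $\sigma \subseteq \psi$;
\item $\sigma \subseteq V^{\natural}$ for some $V$ with $k_{\psi}(V, \pi) = 1$.
\end{enumerate}
\end{proposition}

\begin{proof}
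Let $K$ be the set of $V$ with $k_{\psi}(V, \pi) = 1$. It is finite, and $\psi - T_{K} = \psi(\pi)$ is effective by Proposition~\ref{prop: effective}. If $V \in K$ has minimal height and $V^{-} \neq 0$, then $V^{-}$ has coefficient $1$ in $T_{K}$. So $V^{-} \subseteq \psi$ for such $V$.

We prove (1) by induction on the height of $\sigma$, and then on $|K|$. For height one, use (A3) and Lemma~\ref{lemma: height one}. Otherwise write $\sigma = U^{+}$. If $U \notin K$, Proposition~\ref{prop: raise} gives $\pi = \sF\pi'$, where $\pi'$ has a parameter containing $U^{-}$. Then $U^{-} \rtimes \pi'$ is irreducible, and $\sigma \rtimes \pi = \sN\pi = \sF^{3}\sS\pi'$ has length at most one.

If $U \in K$, take $V \in K$ of minimal height. Then $V^{-}$ has smaller height than $\sigma$, so Lemma~\ref{lemma: remove} applies. It replaces $(\pi, \psi, K)$ by $(V_{1/2} \rtimes \pi, \psi + V^{\natural}, K \setminus \{V\})$. By induction $\sigma \times V_{1/2} \rtimes \pi$ is irreducible, hence so is $\sigma \rtimes \pi$.

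For (2), we repeat this replacement until $K$ is empty, as (1) allows. The final parameter contains $V^{\natural}$ for every $V \in K$, so (1) applies to it. Irreducibility descends to $\sigma \rtimes \pi$ as before.
\end{proof}

\subsection{Exchange}

\begin{proposition}
\label{prop: exchange}
Let $\pi \in \Pi_{\psi_{0}}$, and let $J$ be a finite set of bad blocks $U$ with $I_{\psi_{0}}(U, \pi) = \{0\}$. If $\psi = \psi_{0} + T_{J}$ is effective, then $\pi \in \Pi_{\psi}$.
\end{proposition}

\begin{proof}
We use induction on $|J|$, for all ranks at once. Take $U \in J$ of minimal height. As in the previous proof, $U^{-} \subseteq \psi$. Let $\Pi$ be a leading constituent of $U_{1/2} \rtimes \pi$.

{\bf Step one:} $\Pi$ occurs in $U_{1/2} \rtimes \pi_{1}$ for some $\pi_{1} \in \Pi_{\psi}$.

By Proposition~\ref{prop: constituents} and Lemma~\ref{lemma: formal}, with respect to $\psi_{0} + U^{\flat}$ we have $I(U, \Pi) = [0, 1]$, and $I(V, \Pi) = \{0\}$ for the other $V \in J$. With respect to $\psi_{0} + U^{\natural}$, the first interval is $[-1, 0]$. So Theorem~\ref{thm: bounds} and Lemma~\ref{lemma: identity} give $\Pi \in \Pi_{\psi_{0} + U^{\flat}}$. Now
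\[
\psi_{0} + U^{\flat} + T_{J \setminus \{U\}} = \psi + U^{\natural}
\]
is effective, so $\Pi \in \Pi_{\psi + U^{\natural}}$ by induction. With respect to $\psi + U^{\flat}$, we have
\begin{align}
\label{eq: exchange}
I(U, \Pi) = [1, 2], \qquad I(V, \Pi) = \{1\} \quad \text{for } V \in J \setminus \{U\}.
\end{align}
So $\Pi \notin \Pi_{\psi + U^{\flat}}$, and Lemma~\ref{lemma: identity} provides $\pi_{1}$. From here on, all normalizations are derived from $\psi$.

{\bf Step two:} $U^{+} \rtimes \pi_{1}$ is irreducible.

If $U^{+} \subseteq \psi$, this is Proposition~\ref{prop: irreducibility in packets}(1). Otherwise, since $\psi - T_{J}$ is effective, there is $V \in J$ with $U^{+} \subseteq V^{\natural}$. By Proposition~\ref{prop: irreducibility in packets}(2), it suffices to show $k(V, \pi_{1}) = 1$.

By \eqref{eq: exchange}, some component $\Pi_{2}$ of $U^{+} \rtimes \Pi$ has $k(U, \Pi_{2}) = 1$, and it also has $k(V, \Pi_{2}) = 1$. It occurs in $U_{1/2} \rtimes \pi_{2}$ for some component $\pi_{2}$ of $U^{+} \rtimes \pi_{1}$. The parameter $\psi + 2U^{+}$ of $\pi_{2}$ contains $U^{+}$ and $U^{-}$, so $\pi_{2}$ is rigid at $U$ by Proposition~\ref{prop: irreducibility in packets}(1). Proposition~\ref{prop: constituents}(2) and Theorem~\ref{thm: bounds} force $k(U, \pi_{2}) = 1$. By Lemma~\ref{lemma: remove}, $\Pi_{2} = U_{1/2} \rtimes \pi_{2}$ and $k(V, \pi_{2}) = 1$. Finally $k(V, \pi_{1}) = k(V, \pi_{2})$ by Lemma~\ref{lemma: components}(1), applied to $V$ and the block $U^{+} \subseteq V^{\natural}$, together with Lemma~\ref{lemma: comparison}.

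{\bf Step three:} $\pi_{1} \cong \pi$.

By Step two and the inclusion $U^{-} \subseteq \psi$, the representation $\pi_{1}$ is rigid at $U$. As $k(U, \Pi) = 1$, we again get $k(U, \pi_{1}) = 1$. By Lemma~\ref{lemma: remove}, $U_{1/2} \rtimes \pi_{1}$ is irreducible. So $\Pi$ is a leading constituent of both $U_{1/2} \rtimes \pi_{1}$ and $U_{1/2} \rtimes \pi$, and hence $\pi \cong \pi_{1} \in \Pi_{\psi}$.
\end{proof}

\section{General procedure}
\label{sec: procedure}

We will remove the largest exponents from the Langlands data one at a time. It is not clear in advance that this preserves unitarity. So we run the induction on two consequences of unitarity that it does preserve.

\begin{theorem}
\label{thm: criterion}
Let $\pi$ be irreducible of good parity, and let $\psi$ be a compatible virtual parameter. Suppose
\begin{enumerate}
\item[(i)] $R_{\psi}(\delta_{s}, \pi)$ is holomorphic at $s = 0$ whenever $\delta[1]$ is good;
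\item[(ii)] $h_{\psi}(V, \pi) \leqslant \kappa_{\psi}(V, \pi) + 1$ for every bad block $V$ of height less than $2e(\pi)$.
\end{enumerate}
Then $\psi(\pi)$ is an Arthur parameter and $\pi \in \Pi_{\psi(\pi)}$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lemma: T}, the hypotheses do not depend on $\psi$, so we take $\psi = \psi(\pi)$. It is an Arthur parameter by Proposition~\ref{prop: effective}. We use induction on the rank. If $e = e(\pi)$ is zero, then $\psi = \phi_{\pi}$ and we use (A1). Suppose $e > 0$.

{\bf Step one: lowering.} Choose $\delta$ with $\delta_{e} \subseteq \phi_{\pi}$, and let $\pi'$ be obtained by deleting one copy of $\delta_{e}$ from the Langlands data of $\pi$. Then $\pi'$ has good parity, $e(\pi') \leqslant e$, and $\pi \subseteq \delta_{-e} \rtimes \pi'$. The block $U = \delta[2e]$ is bad, and $\pi = \sF\pi'$ by Proposition~\ref{prop: socle}. By \eqref{eq: multiplicity}, the multiplicity of $U^{+}$ in $\psi$ is $o(U, \pi) \geqslant 1$. So
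\[
\psi' = \psi - U^{+} + U^{-}
\]
is an Arthur parameter, and it is compatible with $\pi'$.

{\bf Step two: comparison of orders.} By \eqref{eq: factor 1}, we have on $X_{s} \rtimes \pi$
\begin{align}
\label{eq: lowering}
R(X^{\theta}_{-s}, \delta_{-e}) \circ R_{\psi}(X_{s}, \pi) = \big(\delta_{-e} \rtimes R_{\psi'}(X_{s}, \pi')\big) \circ R(X_{s}, \delta_{-e}).
\end{align}
Let $X$ be $\delta'_{x}$ with $0 \leqslant x \leqslant e$, or $V_{-1/2}$ with $V$ of height less than $2e$. The exponents of $X$ are greater than $-e$. So $M(X_{s}, \delta_{-e})$ is holomorphic at $s = 0$, and its normalizing factor has order zero. The exponents of $X^{\theta}$ are at least $-e$, so $R(X^{\theta}_{-s}, \delta_{-e})$ is holomorphic. Corollary~\ref{cor: order} gives
\begin{align}
\label{eq: monotone}
\ord_{s = 0} R_{\psi'}(X_{s}, \pi') \geqslant \ord_{s = 0} R_{\psi}(X_{s}, \pi).
\end{align}
Equality holds for $X = \delta'_{e}$, where the first factor of \eqref{eq: lowering} is bijective.

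Put $\kappa'(V) = \kappa_{\psi'}(V, \pi')$. If $V$ has height $2e$, this equality shows $\kappa'(V) = 0$. If $V$ has larger height, then $o(V, \pi') = 0$ and $o_{\psi'}(V) = o_{\psi}(V) = o(V, \pi) = 0$, so again $\kappa'(V) = 0$. If $V$ has smaller height, then \eqref{eq: monotone} and (ii) give
\begin{align}
\label{eq: inherited}
\kappa'(V) \geqslant 0, \qquad h_{\psi'}(V, \pi') \leqslant h_{\psi}(V, \pi) \leqslant 1.
\end{align}
So $\pi'$ satisfies (ii). It satisfies (i) by \eqref{eq: monotone} with $x = 0$. By induction, $\pi' \in \Pi_{\psi(\pi')}$.

{\bf Step three: Exchange.} Now $\pi'$ is unitary, so $\kappa'(V) = k_{\psi'}(V, \pi')$ by Lemma~\ref{lemma: comparison}. By \eqref{eq: inherited}, $\kappa'$ is the characteristic function of a finite set $J$, and $I_{\psi'}(V, \pi') = \{1\}$ for $V \in J$. Therefore $\psi' = \psi(\pi') + T_{J}$, and $I_{\psi(\pi')}(V, \pi') = \{0\}$ for $V \in J$. Proposition~\ref{prop: exchange} gives $\pi' \in \Pi_{\psi'}$.

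{\bf Step four: Raise.} We have $U^{-} \subseteq \psi'$ and $k_{\psi'}(U, \pi') = 0$. By Proposition~\ref{prop: raise}, $\pi = \sF\pi'$ lies in $\Pi_{\psi}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Members of Arthur packets are unitary. Conversely, a unitary $\pi$ of good parity satisfies (i), as noted in Section~\ref{sec: operators}, and it satisfies (ii) by Theorem~\ref{thm: two layers} and Lemma~\ref{lemma: comparison}. So Theorem~\ref{thm: criterion} applies. The multiplicities are given by Proposition~\ref{prop: effective}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: all parameters}]
Suppose $\pi \in \Pi_{\psi}$, and let $J$ be the set of $U$ with $k_{\psi}(U, \pi) = 1$. By \eqref{eq: parameter}, Lemma~\ref{lemma: comparison} and Theorem~\ref{thm: bounds}, we have $\psi = \psi(\pi) + T_{J}$, and $\pi$ is inert at every $U \in J$. Conversely, $I_{\psi(\pi)}(U, \pi) = \{0\}$ whenever $\pi$ is inert at $U$. So the other direction follows from Theorem~\ref{thm: main} and Proposition~\ref{prop: exchange}.
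\end{proof}

\appendix

\section{Proof of Theorem~\ref{thm: unitary group}}
\label{sec: unitary group}

Let $n = p + q$ and $G = Sp(2n, \R)$. Up to conjugacy by a maximal compact subgroup, the Siegel parabolic subalgebras stable under the Cartan involution are $\fq_{p', q'}$ for $p' + q' = n$, with Levi subgroups $U(p', q')$. Let $\mathcal{R}_{p', q'}$ be cohomological induction from $\fq_{p', q'}$ in the middle degree. We use three known facts.

\begin{enumerate}
\item In the good range, $\mathcal{R}_{p', q'}$ takes irreducible representations to irreducible ones and preserves unitarity, and the other degrees vanish (\cite{Vog}, \cite{KV}). Moreover $\mathcal{R}_{p', q'}(Z)$ determines $(p', q')$ and $Z$, as it is the direct image of $Z$ from the closed orbit through $\fq_{p', q'}$ in the partial flag variety.

\item Let $\psi = \chi[1] \oplus \bigoplus_{i} D_{a_{i}}[b_{i}]$ have good parity, with $\chi$ a character and $a_{1} \geqslant a_{2} \geqslant \cdots$. Then every member of $\Pi_{\psi}$ is a constituent of a weakly fair $A_{\fq}(\lambda)$ with Levi subgroup $\prod_{i} U(p_{i}, q_{i})$, where $p_{i} + q_{i} = b_{i}$ (\cite{MR18}, \cite{MR20}).

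\item A weakly fair $A_{\fq}(\lambda)$ of $U(p', q')$ is irreducible or zero (see \cite{Tra}).
\end{enumerate}

Let $\pi$ be as in the theorem. For a large integer $t$, the representation $\Pi = \mathcal{R}_{p, q}(\pi \otimes \det^{t})$ is irreducible and unitary by (1). Its infinitesimal character is that of $\pi$, shifted by $t + (n+1)/2$ in each coordinate. So its coordinates are integers, and we may assume they are all at least $2$. By Theorem~\ref{thm: main}, $\Pi \in \Pi_{\psi}$ for some $\psi$ of good parity.

The infinitesimal character of $\psi$, in $GL(2n+1)$, contains $0$ once and does not contain $1$. A good block $\chi[b]$, with $\chi$ a character, contributes $0$, and also $1$ if $b > 1$. So $\psi$ has the form in (2), and $\Pi$ is a constituent of a weakly fair $A_{\fq}(\lambda)$ with $\fq \subseteq \fq_{p', q'}$, where $p' = \sum p_{i}$ and $q' = \sum q_{i}$.

By induction in stages, this module is $\mathcal{R}_{p', q'}(Z)$, where $Z$ is a weakly fair module $A_{\fq'}(\lambda')$ of $U(p', q')$. This last stage is in the good range, since all coordinates of the infinitesimal character are positive. By (3), $Z$ is irreducible. By (1), $(p', q') = (p, q)$ and $Z \cong \pi \otimes \det^{t}$. Twisting by $\det^{-t}$ preserves the weakly fair range, so $\pi$ is a weakly fair $A_{\fq}(\lambda)$. \qed

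\end{document}
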